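\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\Z}{\mathbb Z}\newcommand{\R}{\mathbb R}\newcommand{\Sp}{\mathbb S^2}
\newcommand{\cG}{\mathcal G}\newcommand{\cN}{\mathcal N}\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}\newcommand{\cQ}{\mathcal Q}\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}\newcommand{\cF}{\mathcal F}\newcommand{\cK}{\mathcal K}
\newcommand{\tf}{\tilde f}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{theo}[lem]{Theorem}
\newtheorem*{theoa}{Theorem A}\newtheorem*{theob}{Theorem B}\newtheorem*{theoc}{Theorem C}

\title{A Tits Alternative for Area-Preserving Homeomorphisms of the Sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We study finitely generated groups of area-preserving homeomorphisms of the sphere that contain no non-abelian free subgroup. We prove that in such a group every element of infinite order with at least three periodic points has a power which is detected by a real-valued homomorphism defined on a subgroup of finite index. It follows that a finitely generated group of area-preserving homeomorphisms of the closed disk either contains a non-abelian free subgroup or is residually virtually abelian. The word ``residually'' cannot be removed: we construct an amenable group of $C^\infty$ area-preserving diffeomorphisms, with two generators, that is not virtually solvable. Thus the classical Tits alternative fails for smooth conservative maps of every surface.
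\end{abstract}

\section{Introduction}

J.~Tits \cite{T} proved that a finitely generated linear group is either virtually solvable or contains a non-abelian free subgroup. For groups of diffeomorphisms this alternative already fails on the circle, where Thompson's group $F$ acts smoothly and faithfully \cite{GS}. A substitute was found by G.~Margulis \cite{M}: a group of circle homeomorphisms with no non-abelian free subgroup preserves a probability measure. If the group preserves orientation, the rotation number is then a homomorphism on it.

In dimension two, conservative groups are expected to be the ones that behave most like linear groups. There is good evidence for this in the differentiable category, where distortion elements and nilpotent subgroups are severely restricted (see \cite{P}, \cite{FH1} and \cite{W}). J.~Franks and M.~Handel \cite{FH3} conjectured that the Tits alternative holds for $C^\infty$ area-preserving diffeomorphisms of compact surfaces, and proved a special case for real-analytic maps in genus zero. We know of no general structure theorem, in any finite or $C^\infty$ regularity, for conservative groups without free subgroups.

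In this work we obtain such a theorem in genus zero, for homeomorphisms, and we show that the conjecture itself is false. Our main result is the following.

\begin{theoa}
Let $G$ be a finitely generated group of area-preserving homeomorphisms of $\Sp$. Then at least one of the following holds:
\begin{itemize}
\item[(1)] $G$ contains a non-abelian free subgroup;
\item[(2)] for every $f\in G$ of infinite order with at least three periodic points, there are a subgroup $G_0$ of finite index and a homomorphism $\chi:G_0\to\R$ which is non-zero on some power of $f$.
\end{itemize}
\end{theoa}

On the disk no condition on $f$ is needed. A group is \emph{residually virtually abelian} if each non-trivial element survives in some virtually abelian quotient.

\begin{theob}
A finitely generated group of area-preserving homeomorphisms of the closed disk either contains a non-abelian free subgroup or is residually virtually abelian. In particular, every action of Thompson's group $F$ by such homeomorphisms has abelian image.
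\end{theob}

The last result disproves the conjecture on every surface, since the example extends by the identity.

\begin{theoc}
There are two $C^\infty$ area-preserving diffeomorphisms of the disk, equal to the identity near the boundary, which generate an amenable group that is not virtually solvable.
\end{theoc}

We do not prove an analogue of Theorem A in positive genus, and Theorem A says nothing about elements with only two periodic points.

The proof is organized around the dichotomy that J.~Conejeros and F.~A.~Tal \cite{CT} used to find non-contractible periodic orbits, and which rests on the forcing theory of P.~Le Calvez and Tal \cite{LT1}. A recurrent transverse trajectory either crosses one of its own deck translates, or is trapped in an annulus where it turns in a definite direction. In the first case we find a configuration of Brouwer lines that we call a ladder. It is the one behind the horseshoes of \cite{LT2}, and we use it to define a height function on the whole group. In the second case we find many invariant annuli with twist, in the spirit of \cite{FH2} and \cite{LT2}. In both cases, two conjugates of $f$ in general position generate a free group, and the finiteness of area turns the absence of general position into a finite orbit. Acting on actual graphs rather than on isotopy classes is an idea of \cite{BHW}. Our non-crossing lemmas are modelled on Behrstock's inequality \cite{B}, and their use on the Tits alternative for cube complexes \cite{CS}.

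Section 2 collects the tools. Section 3 treats homeomorphisms with a ladder and Section 4 those without. Theorems A and B are proved in Section 5, and Section 6 contains the example.

\section{Preliminary results}

We write $\mu$ for the normalized area on $\Sp$ and for its powers on $(\Sp)^k$. A point is \emph{bi-recurrent} if it is positively and negatively recurrent. It is then bi-recurrent for every power of the map.

\subsection{Transverse foliations}

Let $g$ be an orientation-preserving homeomorphism of $\Sp$.

\begin{theo}[\cite{BCL2}, \cite{L1}]
Let $I'$ be an isotopy from the identity to $g$. There is an isotopy $I$ from the identity to $g$, homotopic to $I'$ relative to the set of points fixed throughout $I'$, with the following property. The complement of the set $X$ of points fixed throughout $I$ carries an oriented foliation $\cF$ such that the path of each point under $I$ is homotopic in $\Sp\setminus X$, relative to its endpoints, to a path positively transverse to $\cF$.
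\end{theo}

We call $\cF$ a \emph{transverse foliation} of $g$, and the points of $X$ \emph{singular}. Concatenating the transverse paths along an orbit gives its \emph{trajectory}. Two transverse paths are \emph{equivalent} if they have lifts to the universal covering that meet the same leaves.

Let $N$ be a component of $\Sp\setminus X$. Its universal covering $\tilde N$ is a plane, and $I$ defines a lift $\tilde g$ commuting with the deck transformations. A leaf $\phi$ in $\tilde N$ bounds closed half-planes $R(\phi)$ and $L(\phi)$, on its right and on its left. Transverse paths cross leaves from right to left, and
$$\tilde g(L(\phi))\subset\operatorname{Int}L(\phi),\qquad \tilde g^{-1}(R(\phi))\subset\operatorname{Int}R(\phi).$$
For a right half-plane $R$ and a left half-plane $L$, write $R\to L$ if $\tilde g^n(R)$ meets $L$ for some $n\ge1$. The interiors then meet for all large $n$. We have $R\to L$ whenever a lifted trajectory meets $\partial R$ and later $\partial L$.

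Pairwise disjoint half-planes are cyclically ordered at infinity. Two pairs are \emph{linked} if the four half-planes are disjoint and the pairs alternate. In that case, a path-connected set containing the first pair meets every path-connected set containing the second. The next lemma is the basic forcing argument of \cite{LT1}.

\begin{lem}\label{force}
If $R\to L$, $R'\to L'$, and $\{R,L\}$ is linked with $\{R',L'\}$, then $R\to L'$ and $R'\to L$.
\end{lem}
\begin{proof}
For large $n$, the sets $\tilde g^n(R)\cup L$ and $R'\cup\tilde g^{-n}(L')$ are path-connected, so they meet. The only possibility is that $\tilde g^n(R)$ meets $\tilde g^{-n}(L')$. The other assertion is symmetric.
\end{proof}

We use the following facts from \cite{LT1}; the last one is its Proposition 2.
\begin{itemize}
\item[(F1)] Each compact piece of the trajectory of $x$ is equivalent to a piece of the trajectory of every point close enough to $x$.
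\item[(F2)] A closed transverse loop meets each leaf finitely many times. A simple transverse loop $\Gamma$ meets each leaf at most once and has singular points on both sides. The leaves meeting $\Gamma$ fill an open annulus $U_\Gamma$.
\item[(F3)] The trajectory of a non-singular bi-recurrent point either has a transverse self-intersection, or is equivalent to a simple transverse loop $\Gamma$ described infinitely many times in both directions.
\end{itemize}
In the second case of (F3) we say that the point \emph{follows} $\Gamma$. A transverse self-intersection provides a compact piece $\tilde\gamma$ of a lifted trajectory, from a leaf $\phi$ to a leaf $\phi'$, and a deck transformation $T$, such that $\tilde\gamma$ and $T\tilde\gamma$ meet a common leaf and $\{R(\phi),L(\phi')\}$ is linked with its image under $T$.

\subsection{Periodic points}

\begin{theo}[Franks, Le Calvez; see \cite{BCL1}, Section 2]\label{PB}
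Consider a homeomorphism of the open annulus which is isotopic to the identity and preserves a finite area, and fix a lift. Every rational number strictly between the rotation numbers of two recurrent points is the rotation number of a periodic point.
\end{theo}

\begin{theo}[\cite{L2}]\label{periods}
An orientation- and area-preserving homeomorphism of $\Sp$, other than the identity, with at least three fixed points has periodic orbits of arbitrarily large period.
\end{theo}

\subsection{Nets}

A \emph{graph} is a finite graph embedded in $\Sp$ whose edges are simple arcs. An \emph{$\epsilon$-net} is a connected graph whose complementary components have area less than $\epsilon$. It meets every connected open set of area at least $\epsilon$. Area-preserving homeomorphisms send $\epsilon$-nets to $\epsilon$-nets.

\begin{lem}\label{genpos}
Given graphs $\cK,\cK'$ and $\epsilon>0$, some $\epsilon$-net meets $\cK\cup\cK'$ in a finite set.
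\end{lem}
\begin{proof}
By the Schoenflies theorem, each graph is polygonal in suitable coordinates. Take a very fine net transverse to $\cK$. The points of $\cK$ near which $\cK\cup\cK'$ coincides with $\cK$ are dense in $\cK$: an open arc of $\cK$ either has a point outside $\cK'$, or lies in $\cK'$. Slide the crossings along $\cK$ to such points. Apart from these crossings, the net meets $\cK'$ in a compact set disjoint from $\cK$. A small isotopy supported off $\cK$ makes this set finite.
\end{proof}

\section{Homeomorphisms with a ladder}

A \emph{ladder} for $f$ consists of a transverse foliation of $f$, a component $N$, a deck transformation $T$ of $\tilde N$, a right half-plane $R_0$ and a left half-plane $L_0$, subject to two conditions:
\begin{itemize}
\item the \emph{sources} $R_i=T^iR_0$ and the \emph{sinks} $L_i=T^iL_0$ are pairwise disjoint and occur in the cyclic order $\dots,R_0,L_0,R_1,L_1,\dots$;
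\item $R_0\to L_j$ for some $j\ge1$.
\end{itemize}

In this section and the next, $G$ is a finitely generated group of area-preserving homeomorphisms of $\Sp$ with no non-abelian free subgroup.

\begin{prop}\label{withladder}
If $f\in G$ has a ladder, then some subgroup of finite index containing $f$ has a homomorphism to $\R$ which is non-zero on $f$.
\end{prop}

\subsection{The two sizes of a path}

If $R_0\to L_j$ with $j\ge1$, Lemma \ref{force} applied to $\{R_0,L_j\}$ and $\{R_1,L_{j+1}\}$ gives $R_0\to L_{j\pm1}$. Hence $R_i\to L_k$ whenever $k\ge i$.

A path in $\tilde N$ is \emph{horizontal} if it joins the interiors of two different sinks and avoids all sources. It is \emph{vertical} if it joins the interiors of two different sources and avoids all sinks. The first property is preserved by $\tf$ and the second by $\tf^{-1}$. For a compact path $\sigma$ in $\Sp$, define
\begin{align*}
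u(\sigma)&=\sup\{t\in\Z: f^{-t}\sigma\text{ has a subpath with a horizontal lift}\},\\
s(\sigma)&=\sup\{t\in\Z: f^{t}\sigma\text{ has a subpath with a vertical lift}\},
\end{align*}
and $|\sigma|=\max(u(\sigma),s(\sigma))$. These take values in $\Z\cup\{\pm\infty\}$. They should be thought of as logarithms of an unstable and a stable length.

\begin{lem}\label{sizes}
There are constants $\kappa\ge1$ and $C_m\ge 0$, for $m\ge0$, with the following properties.
\begin{itemize}
\item[(S1)] $u(f\sigma)=u(\sigma)+1$ and $s(f\sigma)=s(\sigma)-1$. Neither function increases on passing to a subpath.
\item[(S2)] For a concatenation, $u(\sigma\sigma')\le\max(u(\sigma),u(\sigma'))+\kappa$, and likewise for $s$.
\item[(S3)] Suppose that $u(\sigma),s(\sigma')>-\infty$. If $\sigma,\sigma'$ are disjoint, then $u(\sigma)+s(\sigma')\le C_0$. If they are simple arcs whose intersection has at most $m$ components, then $u(\sigma)+s(\sigma')\le C_m$.
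\item[(S4)] $N$ contains simple arcs with $u>-\infty$ and simple arcs with $s>-\infty$. It also contains two points such that $|\sigma|$ is bounded below over all paths $\sigma$ joining them.
\item[(S5)] For every $\ell$, each point of $N$ has a neighborhood in which all paths satisfy $|\sigma|\le-\ell$. Each point of $\Sp$ has a neighborhood in which all paths satisfy $|\sigma|\le C_0$.
\end{itemize}
\end{lem}

\begin{proof}
(S1) is clear. Choose $n$ such that $\tf^n(\operatorname{Int}R_i)$ meets $\operatorname{Int}L_k$ whenever $0\le k-i\le6$, and put $\kappa=n+1$. Let $\alpha$ be a horizontal path from $L_j$ to $L_k$, with $j<k$. The pairs $\{L_j,L_k\}$ and $\{R_k,L_{k+1}\}$ are linked, so $L_j\cup\alpha\cup L_k$ meets $R_k\cup\tf^{-n}L_{k+1}$. Hence $\alpha$ meets $\tf^{-n}L_{k+1}$, and $\tf^\kappa\alpha$ meets the interiors of $L_j$, $L_k$ and $L_{k+1}$. In the same way, $\tf^{-\kappa}$ makes a vertical path reach one more source.

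A path that avoids the sources and meets the interiors of three sinks cannot be cut in two without one piece meeting the interiors of two sinks. This gives (S2).

Suppose that $u(\sigma)+s(\sigma')\ge2m\kappa$. After applying a power of $f$, subpaths of $\sigma$ and $\sigma'$ lift to a horizontal path and a vertical path, each joining indices that differ by at least $m+1$. At least $m+1$ translates of the vertical path join a pair of sources linked with the two sinks, and these translates meet the horizontal path. For simple arcs, different translates give different components of $\sigma\cap\sigma'$. This proves (S3).

For (S4) we build a trap. All rays below are simple, proper and polygonal, and lie in the interiors of the sets mentioned. Take a ray $\alpha_0\subset\tf^nR_0$ with its end at infinity in $R_0$, and a ray $\beta_4\subset L_4$, meeting only at their common origin. The line $\alpha_0\cup\beta_4$ has $R_1,R_2,\tf^nL_2,\tf^nL_3$ on one side, say $\Delta$, and $R_{-1},\tf^nL_5$ on the other. Put
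$$U_i=\tf^{2n}R_i,\qquad S_k=\tf^{-2n}L_k.$$
For $i=1,2$ the set $U_i$ meets $\tf^nL_5$ and misses $\alpha_0$. So it contains a ray $\alpha_i$ in $\Delta$, coming from infinity in $R_i$ and stopping on $\beta_4$. For $k=2,3$ the set $S_k$ meets $R_{-1}$ and misses $\beta_4$. So it contains a ray $\beta_k$ in $\Delta$, coming from infinity in $\tf^nL_k$ and stopping on $\alpha_0$.

The rays $\alpha_0,\alpha_2$ and a segment of $\beta_4$ bound a half-strip containing $\alpha_1$. The last parts of $\beta_2$ and $\beta_3$ cross this half-strip from $\alpha_2$ to $\alpha_0$. Let $\beta_{k'}$ be the one farther from $\beta_4$, and let the last part of the other, $\beta_k$, meet $\alpha_1$ at $x$. Then $x\in U_1\cap S_k$, and the component $\Omega$ of
$$\tilde N\setminus(U_0\cup U_2\cup S_4\cup S_{k'})$$
containing $x$ is bounded.

Each $\tf^{2n}L_j$ misses $\overline\Omega$. Indeed, it either lies in the interior of $S_4$ or $S_{k'}$, or is an unbounded connected set disjoint from the four removed sets. Likewise each $\tf^{-2n}R_j$ misses $\overline\Omega$. Therefore a path in $\overline\Omega$ from $x$ to $\partial\Omega$ becomes horizontal under $\tf^{2n+1}$ if it ends in $S_4\cup S_{k'}$, and vertical under $\tf^{-2n-1}$ otherwise. Since $N$ is not compact, it has a point outside the projection of $\overline\Omega$. Every path from the projection of $x$ to that point has $|\sigma|\ge-2n-1$. Following $\alpha_1$ and $\beta_k$ from $x$ to $\partial\Omega$ gives polygonal paths of both kinds, and (S2) lets us pass to simple subarcs. This proves (S4).

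A lifted flow box meets at most one sink and at most one source, which gives the first part of (S5). A point outside $N$ has a neighborhood disjoint from the two arcs of (S4). So the second part follows from (S3), after increasing $C_0$.
\end{proof}

By (S2) and (S5), if $\Lambda>C_0$ and $u(\sigma)\ge\Lambda$, then $\sigma$ has an initial subpath with $\Lambda\le u\le\Lambda+\kappa$. The same holds for $s$, and for the maximum of two conjugates of these functions. We call this \emph{stopping $\sigma$ at size $\Lambda$}.

Two points are \emph{$(C,t)$-separated} if every path joining them satisfies $\max(u-t,s+t)\ge-C$. This means that their images under $f^{-t}$ are $(C,0)$-separated. The set of such pairs is coanalytic, hence measurable. Two points are \emph{equivalent} if they are not $(C,0)$-separated for any $C$.

By (S2) this is an $f$-invariant equivalence relation, and by (S5) its classes are closed in $N$. There are at least two classes in $N$ by (S4), hence at least three by connectedness. Let $D\subset(\Sp)^3$ be the set of triples of pairwise inequivalent points. It has non-empty interior, by (S2) and (S5).

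\subsection{A height function on the group}

For a graph $\cK$, let $u(\cK)$ and $s(\cK)$ be the maxima of $u$ and $s$ over its edges. By (S4) and (S5) there are two open disks such that $|\sigma|$ is bounded below on the paths from one to the other. Choose $\epsilon$ smaller than their areas. Let $\cG$ be an $\epsilon$-net whose edges include an arc with $u>-\infty$ and an arc with $s>-\infty$, and let $M\ge2$ be its number of edges. Define
$$h(g)=u(g\cG),\qquad g\in G.$$
Fix a finite symmetric generating set of $G$ containing $f$, and write $\|g\|$ for the word length.

\begin{lem}\label{height}
The function $h$ is finite and $K$-Lipschitz for some $K\ge1$. Moreover $h(fg)=h(g)+1$, and $s(g\cG)+h(g)$ is bounded. Every $\epsilon$-net meeting some $g\cG$ in a finite set has finite $u$ and $s$.
\end{lem}
\begin{proof}
An $\epsilon$-net $\cN$ meets the images of both disks under each $f^t$. By (S2),
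$$\max(u(\cN)-t,\ s(\cN)+t)\ge-C\quad\text{for all }t\in\Z,$$
where $C$ depends only on the number of edges. So if $u(\cN),s(\cN)<+\infty$, then both are finite and their sum is at least $-2C-1$.

If $\cN,\cN'$ are equal or meet in a finite set, then (S3) bounds $u(\cN)+s(\cN')$ and $s(\cN)+u(\cN')$ from above in terms of the number of intersection points. Thus $u$ and $s$ are finite on $\cG$. Finiteness passes from $\cN$ to $\cN'$, and $|u(\cN)-u(\cN')|$ is bounded in terms of the numbers of edges and of intersection points.

For each generator $a$, Lemma \ref{genpos} gives an $\epsilon$-net $\cN_a$ meeting $\cG\cup a\cG$ in a finite set. Apply the above to $g\cG$, $g\cN_a$, $ga\cG$. The bounds do not depend on $g$.
\end{proof}

Replacing $\cG$ by an iterate, we assume $h(1)=0$. For $\gamma\in G$ put
$$u_\gamma(\sigma)=u(\gamma^{-1}\sigma),\qquad s_\gamma(\sigma)=s(\gamma^{-1}\sigma),\qquad h_\gamma(g)=h(\gamma^{-1}g).$$
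Note that $u_{\gamma f^t}=u_\gamma-t$ and $s_{\gamma f^t}=s_\gamma+t$.

\subsection{A three point lemma}

Given $C\ge0$, put $\Lambda=C+C_0+\kappa+1$ and $t_C=\Lambda+C+3\kappa+1$. Let $\cO(C,n)\subset D$ be the set of triples whose three pairs are $(C,t)$-separated for $t=0$, for some $t\in[t_C,n]$, and for some $t\in[-n,-t_C]$. By Poincar\'e recurrence, $\cO(C,n)$ fills as much of the measure of $D$ as we wish, for suitable $C$ and $n$. The definition gives:
\begin{itemize}
\item[$(\dagger)$] if a path joins two points of a triple in $\cO(C,n)$, and one of $u,s$ is less than $-C-n$ on it, then the other exceeds $\Lambda+3\kappa$.
\end{itemize}
Any two points can be joined by a simple arc meeting a given graph with at most $M$ edges in at most $M+2$ points.

\begin{lem}\label{twoarcs}
There are two simple arcs in $N$ with $u>-\infty$, and neighborhoods of them, such that $|\sigma|$ is bounded below on the paths joining these neighborhoods. The same holds with $s$ in place of $u$.
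\end{lem}
\begin{proof}
Join two points of a triple in $\cO(C,n)$ by a simple arc meeting $f^k\cG$ in at most $M+2$ points. For large $k$, (S3) gives $s<-C-n-2\kappa$ on this arc, so $u>\Lambda+3\kappa$ by $(\dagger)$. Stop it at size $\Lambda$ from each end. A path joining the two resulting arcs with $|\sigma|<-C-n-2\kappa$ would contradict $(\dagger)$ and (S2). Finally pass to subarcs in $N$, and to neighborhoods by (S5).
\end{proof}

Say that $\gamma,\gamma'\in G$ \emph{$c$-cross} if, for each of the four choices of $a,a'\in\{u,s\}$, some graph $\cK_{aa'}$ with at most $M$ edges satisfies $a_\gamma(\cK_{aa'})\ge c$ and $a'_{\gamma'}(\cK_{aa'})\ge c$.

\begin{lem}\label{three}
For all $C,n$ there is $c$ such that, if $\gamma\cO(C,n)$ meets $\gamma'\cO(C,n)$, then $\gamma$ and $\gamma'$ do not $c$-cross.
\end{lem}
\begin{proof}
Choose $c$ so that $C_{M+2}-c\le\min(C_0-\Lambda,\,-C-n-\kappa-1)$. Let $(x_1,x_2,x_3)$ be a common triple, and suppose that the four graphs exist.

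For each graph $\cK_{aa'}$ and each $i$, join $x_i$ to another point of the triple by a simple arc meeting the graph in at most $M+2$ points. Call $a_\gamma$ and $a'_{\gamma'}$ the \emph{major} sizes of this arc, and the other two functions its \emph{minor} sizes. By (S3) the minor sizes are at most $C_{M+2}-c$, so by $(\dagger)$ the major sizes exceed $\Lambda$. Stop the arc when the larger major size reaches $\Lambda$. We obtain twelve arcs, each with both major sizes at most $\Lambda+\kappa$ and at least one of them at least $\Lambda$.

Two arcs issuing from different points are disjoint if their graphs share the index $a$ or the index $a'$. Otherwise their concatenation would contradict $(\dagger)$. Together with (S3), this gives the following rule. \emph{If two of the three arcs of $\cK_{aa'}$ have major $\gamma$-size at least $\Lambda$, then all three arcs of the graph obtained by changing $a$ have major $\gamma$-size at most $C_0-\Lambda$. Their major $\gamma'$-size is therefore at least $\Lambda$.} The same rule holds with $\gamma,\gamma'$ exchanged.

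By symmetry, assume that two arcs of $\cK_{uu}$ have major $\gamma$-size at least $\Lambda$. Apply the rule along the cycle $\cK_{uu},\cK_{su},\cK_{ss},\cK_{us},\cK_{uu}$. All the arcs of $\cK_{uu}$ and of $\cK_{ss}$ then have major $\gamma$-size at least $\Lambda$, and both $\gamma'$-sizes at most $C_0-\Lambda$. By (S3), the arc of $\cK_{uu}$ from $x_1$ meets the arc of $\cK_{ss}$ from $x_2$. This yields a path from $x_1$ to $x_2$ with
$$\max(u_{\gamma'},s_{\gamma'})\le C_0-\Lambda+\kappa<-C,$$
a contradiction.
\end{proof}

Suppose that $\mu(\gamma D\cap\gamma'D)>0$. Then $\gamma\cO(C,n)\cap\gamma'\cO(C,n)$ has positive measure for some $C,n$. Applying Poincar\'e recurrence and Lemma \ref{three}, we obtain:
\begin{itemize}
\item[$(\ddagger)$] there are $c$ and sets $\cT,\cT'\subset\Z$, unbounded above and below, such that $\gamma f^t$ and $\gamma'f^{t'}$ do not $c$-cross for any $t\in\cT$, $t'\in\cT'$.
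\end{itemize}
Testing with the graphs $g\cG$, and increasing $c$, we see that for such $t,t'$ one of the four \emph{quadrants}
$$\{g\in G:\ \pm(h_\gamma(g)-t)\ge c,\ \pm(h_{\gamma'}(g)-t')\ge c\}$$
is empty.

\subsection{Two finite orbits}

Call the functions $\pm h_\gamma$ the two \emph{ends} of $\gamma$. Two ends $e,e'$ are \emph{equivalent} if, for every sequence in $G$, $e(g_n)\to+\infty$ exactly when $e'(g_n)\to+\infty$. They are \emph{disjoint} if $\min(e,e')$ is bounded above.

\begin{lem}
A subgroup $G_1$ of finite index, containing $f$, preserves the equivalence class of $h$ or that of $-h$.
\end{lem}
\begin{proof}
Let $\mu(\gamma D\cap\gamma'D)>0$, and let $e,e'$ be ends of $\gamma,\gamma'$. We claim that they are equivalent or disjoint. Otherwise, up to symmetry, there is a sequence on which $e\to+\infty$ while $e'$ is bounded above. Choose a large level for $e'$ allowed by $(\ddagger)$, then an element $g'$ with $e'(g')$ far above it, and then an allowed level for $e$ far above $e(g')$ and $e(1)$. The identity, $g'$ and the sequence occupy three quadrants. The fourth is non-empty because the ends are not disjoint. This contradicts $(\ddagger)$.

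If all four pairs of ends were disjoint, the sets $\{|h_\gamma|>r\}$ and $\{|h_{\gamma'}|>r\}$ would be disjoint for large $r$. The element $\gamma f^n\gamma^{-1}$ adds $n$ to $h_\gamma$, and similarly for $\gamma'$. So large powers would generate a free group by ping-pong. Hence $\gamma$ and $\gamma'$ have an equivalent pair of ends.

Consider the graph whose vertices are the classes of ends and whose edges are the pairs $\{[h_\gamma],[-h_\gamma]\}$. The group $G$ acts transitively on its edges. Among more than $1/\mu(D)$ edges two share a vertex, so a finite set of vertices meets every edge. Thus either the graph is finite, or its vertices of infinite degree form a non-empty finite invariant set. In both cases $[h]$ or $[-h]$ has a finite orbit.
\end{proof}

The properties (S1)--(S5) are symmetric under exchanging $(f,u,s)$ with $(f^{-1},s,u)$. So we may assume that $G_1$ preserves the class of $h$.

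\begin{lem}\label{invD}
A subgroup $G_2\subset G_1$ of finite index, containing $f$, preserves $D$ up to null sets.
\end{lem}
\begin{proof}
It suffices to show that $\gamma\in G_1$ and $\mu(D\cap\gamma D)>0$ imply $\gamma D\subset D$ up to a null set. The $G_1$-translates of $D$ are then equal or disjoint modulo null sets.

By recurrence, for almost every pair $(x,y)$ with $\gamma^{-1}x,\gamma^{-1}y$ inequivalent, there is $C$ such that $\gamma^{-1}x,\gamma^{-1}y$ are $(C,r)$-separated for arbitrarily large $r$. Suppose that such $x,y$ are equivalent. Apply $(\ddagger)$ to the identity and $\gamma$. Choose successively
$$t_1\in\cT,\quad g_1\in G,\quad t_1'\in\cT',\quad r,\quad t_2'\in\cT',\quad g_2\in G,\quad t_2\in\cT,$$
where $r$ is a separation level, $h(g_1)\gg t_1$, $h_\gamma(g_2)\gg t_2'$, and each number is large in terms of the earlier choices.

At the levels $(t_1,t_1')$, three of the four graphs required for crossing exist. They are $\cG$, $g_1\cG$, and a net $f^k\cG$ with $k$ large, since $h$ and $h_\gamma$ are equivalent. The same holds at $(t_2,t_2')$, with $g_2\cG$. Consequently no graph with at most $M$ edges satisfies
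$$(s\ge c-t_1\text{ and }u_\gamma\ge c+t_1')\quad\text{or}\quad(u\ge c+t_2\text{ and }s_\gamma\ge c-t_2').$$

Iterating the arcs of Lemma \ref{twoarcs}, we find two arcs with $u\ge c+t_2$ that no path with sufficiently negative $|\sigma|$ can join. We also find two such arcs with $s\ge c-t_1$. Since $x,y$ are equivalent, some path from $x$ to $y$ misses an arc $\sigma^+$ of the first kind and an arc $\sigma^-$ of the second. Its image contains a simple arc $\tau$ from $x$ to $y$. Either $u_\gamma(\tau)\ge r-C\ge c+t_1'$, or $s_\gamma(\tau)\ge-r-C\ge c-t_2'$. Then $\tau\cup\sigma^-$ or $\tau\cup\sigma^+$ is a forbidden graph.
\end{proof}

\subsection{End of the proof of Proposition \ref{withladder}}

Choose $\cO(C,n)$ with more than half the measure of $D$. Any two of its $G_2$-translates meet. So there is a single $c$ such that no two elements of $G_2$ $c$-cross.

\medskip\noindent\emph{Step 1: a limit height.} There is $c_1$ such that, for each $g\in G_2$ and all $z,z'\in G$ with $h(z)$ large enough in terms of $g$,
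\begin{equation}\label{mono}
h(z')\ge h(z)+c_1\ \Longrightarrow\ h(gz')\ge h(gz)-c_1.
\end{equation}
Otherwise $z$, $z'$, the identity and a high power of $f$ would occupy four quadrants for $h$ and $h_{g^{-1}}$.

We claim that $h(gf^t)-t$ stays bounded as $t\to+\infty$. Put $d(t)=\min\{\|z\|:h(z)\ge t\}$. Since $h$ is $K$-Lipschitz, $d(t+k)\ge d(t)+k/K-1$ for $t,k\ge0$. Let $t'=h(gf^t)$ with $t$ large. Applying \eqref{mono} with $f^t$ in either role gives
$$d(t'-c_1)\le d(t+c_1)+\|g\|,\qquad d(t-c_1)\le d(t'+c_1+1)+\|g\|,$$
and the claim follows. A diagonal argument now gives $t_k\to+\infty$ such that, for each $g\in G_2$, the integer $h(gf^{t_k})-t_k$ is eventually constant. Call its value $\psi(g)$.

We have $\psi(1)=0$, $\psi(fg)=\psi(g)+1$ and $|\psi(gf)-\psi(g)|\le K$. Moreover \eqref{mono} holds for $\psi$ on all of $G_2$. Sandwiching $\psi(a)$ and $\psi(b)$ between the heights of two powers of $f$, we obtain
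$$|\psi(ga)-\psi(gb)|\le K|\psi(a)-\psi(b)|+c_2$$
with $c_2$ uniform. Apply this to $g^{-1}$ and combine it with \eqref{mono}. We get $c_3\geq1$ such that, for all $g,a,b\in G_2$,
\begin{equation}\label{order}
\psi(b)-\psi(a)=k\ge c_3\ \Longrightarrow\ \psi(gb)-\psi(ga)\ge k/2K.
\end{equation}
Write $a<b$ if $\psi(ga)<\psi(gb)$ for every $g\in G_2$. This is a left-invariant partial order. By \eqref{order}, $a$ and $b$ are comparable whenever $|\psi(b^{-1}a)|\ge c_3$.

\medskip\noindent\emph{Step 2: close pairs and far pairs.} Let $\tau_1,\tau_2$ be the arcs with $s>-\infty$ from Lemma \ref{twoarcs}, and let $Q\subset(\Sp)^2$ be the product of their open neighborhoods. For $\ell\ge1$, let $P$ be the open set of pairs joined by a path that misses $f^\ell\cG\cup f^{-\ell}\cG$.

If $gP$ meets $Q$, then some path with $|\sigma|$ bounded below misses both $gf^{\ell}\cG$ and $gf^{-\ell}\cG$. By (S3) and Lemma \ref{height},
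\begin{equation}\label{gap}
h(gf^\ell)\le c_4\quad\text{or}\quad h(gf^{-\ell})\ge-c_4,
\end{equation}
where $c_4\ge 0$ does not depend on $\ell$. Fix $\ell>2K(c_3+c_4)$. If $|\psi(g)|<c_3$, then \eqref{order} gives $\psi(gf^\ell)>c_4$ and $\psi(gf^{-\ell})<-c_4$. Applying \eqref{gap} to $f^{-t_k}gf^{t_k}$, we conclude that
\begin{equation}\label{apart}
gf^{t_k}P\cap f^{t_k}Q=\emptyset\quad\text{for all large }k.
\end{equation}

On the other hand, $P$ meets $f^{-n}Q$ for some $n$. To see this, take an $\epsilon$-net meeting $f^\ell\cG\cup f^{-\ell}\cG$ in a finite set. It has $u>-\infty$ by Lemma \ref{height}. By (S2) and (S5), it contains an arc $\sigma$ with $u(\sigma)>-\infty$ that misses both nets. For large $n$, the arc $f^n\sigma$ meets $\tau_1$ and $\tau_2$, by (S3).

\medskip\noindent\emph{Step 3: the homomorphism.} For a $\mu$-random $y\in(\Sp)^2$, consider the random subsets
$$\{\gamma\in G_2:y\in\gamma f^{t_k}P\},\qquad\{\gamma\in G_2:y\in\gamma f^{t_k}Q\}.$$
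Their joint law is invariant under left translation. Let $(\cP,\cQ)$ be distributed according to a weak limit of these laws. By \eqref{apart}, almost surely each element of $\cP$ is comparable with each element of $\cQ$. The event $\{1\in\cP,\ f^{-n}\in\cQ\}$ has probability $\mu(P\cap f^{-n}Q)>0$. We condition on the invariant event that both sets are non-empty. By Poincar\'e recurrence for $f$, the sets $\psi(\cP)$ and $\psi(\cQ)$ are then almost surely unbounded above and below.

Divide $\cP$ into \emph{blocks}, putting two elements in the same block when no element of $\cQ$ lies between them. The blocks are ordered like $\Z$, and this ordered set depends equivariantly on $(\cP,\cQ)$. For every $a\in G_2$, the function $\gamma\mapsto\psi(a^{-1}\gamma)$ takes strictly larger values on later blocks. Let $i(a)$ be the position of the first block on which it takes a positive value.

The difference $i(a)-i(1)$ does not depend on the numbering of the blocks. It is bounded by a constant depending on $a$, because \eqref{order} shows that $|\psi|\le|\psi(a)|+c_3$ on the blocks strictly between these two positions. Define
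$$\chi(a)=\mathbb E[\,i(a)-i(1)\,].$$
By invariance, $\mathbb E[i(ab)-i(a)]=\chi(b)$, so $\chi$ is a homomorphism. Finally, $i(f^m)-i(1)$ is non-negative for $m\ge0$ and tends to $+\infty$. Hence $\chi(f)>0$. \qed

\section{Homeomorphisms without ladders}

\begin{prop}\label{without}
Let $f\in G$ preserve orientation, have infinite order, and have at least three periodic points. If no positive power of $f$ has a ladder, then conclusion (2) of Theorem A holds for $f$.
\end{prop}

\subsection{Trajectories are trapped in annuli}

Fix a transverse foliation of a power of $f$. Let $\lambda$ be a transverse line in $\tilde N$ with $\lambda(r+1)=T\lambda(r)$ for a deck transformation $T$. Let $\phi_r$ be the leaf through $\lambda(r)$, and let $\tilde U$ be the union of these leaves.

Suppose that a lifted trajectory of a bi-recurrent point enters $\tilde U$ through a leaf $\phi\not\subset\tilde U$, and later leaves it through a leaf $\phi'$. In between it meets the leaves $\phi_v$ for $v$ in an interval $(r,r')$. This interval is bounded by (F2), since by recurrence each compact piece of the trajectory is part of a closed transverse loop.

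The half-planes $R(\phi)$ and $L(\phi')$ are disjoint from $\tilde U$, so each lies on one side of $\lambda$. For every $\eta>0$, the first lies between $\phi_r$ and $\phi_{r+\eta}$, and the second between $\phi_{r'-\eta}$ and $\phi_{r'}$. We call them the \emph{entrance} at position $r$ and the \emph{exit} at position $r'$. The leaves $\phi_v$ and the line $\lambda$ determine the cyclic order of all such half-planes.

If an entrance $R$ at $r$ and an exit $L$ at $r'>r+1$ lie on the same side and $R\to L$, then their translates form a ladder. By hypothesis this never happens.

\begin{lem}\label{follow}
Every non-singular bi-recurrent point follows a simple loop. All bi-recurrent points near it follow the same loop, up to equivalence.
\end{lem}
\begin{proof}
Otherwise (F3) gives a transverse self-intersection, with data $\tilde\gamma$ and $T$. A recurrent trajectory on the sphere crosses no closed leaf. So, after possibly inverting $T$, a subpath of $\tilde\gamma$ joins some leaf to its image under $T$. Its translates define a line $\lambda$ as above.

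The first and last leaves of $\tilde\gamma$ are not in $\tilde U$, because their half-planes are disjoint from their images under $T$. Hence $\tilde\gamma$ has an entrance and an exit, at positions differing by more than $1$. If they were on opposite sides of $\lambda$, this pair would not be linked with its image. So they are on the same side, and we have a ladder. The second assertion follows from (F1) and (F2).
\end{proof}

\begin{lem}\label{nested}
Let $\Gamma,\Gamma'$ be loops followed by bi-recurrent points. Suppose that they separate two singular points $a,b$, and wind in opposite directions in $\Sp\setminus\{a,b\}$. Then the closure of one of $U_\Gamma,U_{\Gamma'}$ misses $a$, and the closure of the other misses $b$.
\end{lem}
\begin{proof}
Suppose first that $\Gamma'$ meets both components of $\Sp\setminus U_\Gamma$. It then crosses $U_\Gamma$ in both directions. Take for $\lambda$ a lift of $\Gamma$. We get relations $R\to L'$ and $R'\to L$, where $R,L$ are on the left of $\lambda$ and $R',L'$ are on its right. Translate the second pair so that the position of $L$ exceeds that of $R$ by more than $1$.

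Choose $v$ smaller and $v'$ larger than all four positions. Since $\Gamma$ is followed, $R(\phi_v)\to L(\phi_{v'})$. Lemma \ref{force}, applied to this pair and $\{R',L\}$, gives $R(\phi_v)\to L$. Applied to this new pair and $\{R,L'\}$, it gives $R\to L$. This is a ladder, which is excluded.

Thus $\Gamma'$ misses a component $Y$ of $\Sp\setminus U_\Gamma$, say the one on the right of $\Gamma$. The set $Y$ is connected and contains $a$ or $b$, so it lies on the left of $\Gamma'$. Leaves cross both loops from left to right. A leaf meeting both would accumulate in the future on $Y$ while staying on the right of $\Gamma'$, which is impossible. If $Y$ is on the left of $\Gamma$, use the past instead. Therefore $U_\Gamma$ and $U_{\Gamma'}$ are disjoint essential annuli, and the conclusion follows.
\end{proof}

\subsection{Invariant bands}

Replace $f$ by a power with three fixed points, and take a transverse foliation for which these are singular. By Theorem \ref{periods} there is a non-fixed periodic point. It follows a simple loop, which separates two singular points $a,b$. In the annulus $A=\Sp\setminus\{a,b\}$, for the lift given by the isotopy, this point has non-zero rotation number, while a third singular point has rotation number zero. By Theorem \ref{PB}, the rotation numbers of periodic points in $A$ include all rationals of some open interval.

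Let $\cR$ be the set of bi-recurrent points whose orbit is relatively compact in $A$ and has a rotation number $\rho$. Every non-empty compact subset of $A$ invariant under a power of $f$ meets $\cR$. Almost every point with relatively compact orbit belongs to $\cR$.

For each rational $r=p/q$, take a transverse foliation $\cF_r$ of $f^q$, starting from an isotopy that fixes $a,b$ and corresponds to the $q$-th power of our lift translated by $-p$. If $x\in\cR$ is singular for $\cF_r$, then $\rho(x)=r$. Otherwise $x$ follows a simple loop with winding number $1$, $0$ or $-1$ in $A$. The returns of $x$ close up to positive powers of this loop, so that
$$\rho(x)\ge r,\qquad \rho(x)=r,\qquad\text{or}\qquad \rho(x)\le r,$$
respectively. By Lemma \ref{follow}, $\rho$ is continuous on $\cR$. This is a variant of a theorem of \cite{LT2}, proved there under a different hypothesis.

A \emph{band} is an essential open annulus, relatively compact in $A$ and invariant under a power of $f$. It is \emph{twisted} if it contains periodic points with different rotation numbers. It is \emph{good} if, in addition, $\rho$ takes finitely many values on $\partial B\cap\cR$.

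\begin{lem}\label{bands}
Let $z_1,z_2,z_3\in A$ be periodic points with distinct rotation numbers, all in an open interval $J$. Then one of them lies in a good band $B$ with $\rho(\overline B\cap\cR)\subset J$.
\end{lem}
\begin{proof}
Order the points, and choose rationals $r_0<r_1<r_2<r_3$ in $J$ with $r_{i-1}<\rho(z_i)<r_i$. Let $\Omega$ be the set of points of $A$ having a neighborhood in which, for each $j$, all bi-recurrent points follow one and the same loop of $\cF_{r_j}$. It is open and invariant under a power of $f$. It contains every $w\in\cR$ with $\rho(w)\notin\{r_0,\dots,r_3\}$.

Let $U_i$ be the component of $\Omega$ containing $z_i$. For each $j$, it lies in the closure of the annulus of a single loop of $\cF_{r_j}$. By Lemma \ref{nested}, at most one $\overline{U_i}$ contains $a$ and at most one contains $b$. So some $U=U_i$ is relatively compact in $A$. It is invariant under a power of $f$. We have $\rho\in[r_{i-1},r_i]$ on $\overline U\cap\cR$, and $\rho\in\{r_{i-1},r_i\}$ on $\partial U\cap\cR$.

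Let $V$ be a periodic open disk that is relatively compact in $A$. By recurrence, $\rho$ is constant on $V\cap\cR$. By continuity it takes the same value on the non-empty set $\partial V\cap\cR$.

Let $B$ be the union of $U$ with the components of its complement that contain neither $a$ nor $b$. Then $\partial B\subset\partial U$. Since $\rho(z_i)$ is not a boundary value, $B$ is not a disk, so it is a band. The components of $B\setminus\overline U$ are periodic disks with boundary in $\overline U$. Hence $\rho\in[r_{i-1},r_i]$ on $\overline B\cap\cR$. Near a point of $\partial B\cap\cR$ there are points of $B\cap\cR$ with $\rho\ne\rho(z_i)$. So $B$ is twisted, by Theorem \ref{PB}.
\end{proof}

Bands obtained from disjoint intervals have disjoint closures, since otherwise the intersection would meet $\cR$. For the same reason, \emph{every good band $B$ contains the closures of infinitely many good bands, with these closures pairwise disjoint.} Indeed, apply the lemma to periodic points of $B$, using disjoint intervals that avoid $\rho(\partial B\cap\cR)$.

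For a band $B$, let $B^-$ and $B^+$ be the components of $\Sp\setminus\overline B$ containing $a$ and $b$. Bands with disjoint closures are linearly ordered from $a$ to $b$. If $B_1<B_2$, a simple closed curve separates their closures. Hence
\begin{equation}\label{cover}
B_2^-\cup B_1^+=\Sp,\qquad \mu(B_2^-)+\mu(B_1^+)>1.
\end{equation}

\begin{lem}\label{pingpong}
Let $B_1,B_2$ be twisted bands and let $\gamma\in G$. Then one of the four sets $B_1^\pm\cap\gamma B_2^\pm$ is empty.
\end{lem}
\begin{proof}
Write $B=B_1$ and $B'=\gamma B_2$, and suppose that all four sets are non-empty. A power $g$ of $f$ preserves $B$ and fixes two points $x,y\in B$ with different rotation numbers. A conjugate $g'$ of a power of $f$ does the same for $B'$. We consider only simple arcs avoiding the $G$-orbits of these four points, which form a countable set.

A \emph{bridge} of $B$ is an arc with interior in $B$ joining the two components of $\Sp\setminus B$. Its lifts cut the universal covering of $B$ into consecutively numbered strips. Let $w(\sigma)$ be the difference between the numbers of the strips containing fixed lifts of $x$ and $y$. Then $w(g\sigma)-w(\sigma)$ is a non-zero constant. Bridges with disjoint interiors have values of $w$ differing by at most $1$. Define $w'$ for $B'$ in the same way.

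Each connected open set $B'^\pm$ contains a bridge $\zeta^\pm$ of $B$, and each $B^\pm$ contains a bridge $\zeta'^\pm$ of $B'$. Take $r$ larger than $2$ plus the absolute values of $w(\zeta^\pm)$ and $w'(\zeta'^\pm)$. Let $Y$ be the set of arcs containing a bridge of $B$ with $|w|>r$, and define $Y'$ similarly. Both sets are non-empty.

An arc in $Y'$ contains a bridge of $B'$ whose interior meets both $\zeta'^-$ and $\zeta'^+$. So it contains a bridge of $B$ lying in $B'$, and this bridge is disjoint from $\zeta^-$. Therefore all the bridges of $B$ in the arc have $|w|\le r$. Thus $Y\cap Y'=\emptyset$, and $g^nY'\subset Y$ for $|n|>2r$. Symmetrically, $g'^nY\subset Y'$. By ping-pong, $G$ contains a non-abelian free group, a contradiction.
\end{proof}

\subsection{End of the proof of Proposition \ref{without}}

Let $B$ be a good band with $\mu(B^+)>1/2$. Let $V_B$ be the component of $\bigcup_{\gamma\in G}\gamma B^-$ containing $B^-$. It has a finite $G$-orbit, by finiteness of area. We claim that
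\begin{equation}\label{confine}
V_B\cap B^+=\emptyset.
\end{equation}
Otherwise there is a chain $B^-=\gamma_0B^-,\dots,\gamma_kB^-$ in which consecutive sets meet and the last one meets $B^+$. Choose good bands $B_0<\dots<B_{k+1}$ with disjoint closures in $B$. We show by induction that $\gamma_jB^-\subset B_{j+1}^-$. For $j=k$ this is a contradiction.

The case $j=0$ is clear. Assume the inclusion for $j$, and put $\gamma=\gamma_{j+1}$. Then $\gamma B_0^-$ meets $B_{j+1}^-$. The set $\gamma B_0^+$ meets both $B_{j+1}^-$ and $B_{j+1}^+$, for reasons of area. By Lemma \ref{pingpong}, $\gamma B_0^-$ misses $B_{j+1}^+$. So $\gamma B^-\subset B_{j+2}^-$ by \eqref{cover}. This proves \eqref{confine}.

Use Lemma \ref{bands} with eight intervals having disjoint closures. By \eqref{cover}, at most one of the resulting bands has both $\mu(B^-)\le1/2$ and $\mu(B^+)\le1/2$. After exchanging $a$ and $b$ if necessary, four of them, $B_1<B_2<B_3<B_4$, satisfy $\mu(B_i^+)>1/2$.

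For $i=2,3$, choose good bands $C<C'<C''$ with disjoint closures in $B_i$, and put $E_i=V_{C''}\setminus V_C$. By \eqref{confine}, $C'\subset E_i\subset B_i$. So $E_i$ has positive area, and it has a finite $G$-orbit.

Let $Z^-$ be the complement of the component of $\Sp\setminus\overline{V_{B_1}}$ containing $b$. Let $Z^+$ be the component of $\Sp\setminus V_{B_4}$ containing $b$. Both are non-separating continua. The components used to define them have positive area, so both have finite $G$-orbits. Moreover $Z^-$ misses $B_1^+$ and $Z^+$ misses $B_4^-$. Hence $A^*=\Sp\setminus(Z^-\cup Z^+)$ is an essential open annulus in $A$, in which $E_2$ and $E_3$ are relatively compact.

The orientation-preserving elements of $G$ that preserve each of $Z^-,Z^+,E_2,E_3$ form a subgroup $G_0$ of finite index. For $g\in G_0$, choose a lift to the universal covering of $A^*$. Let $\chi(g)$ be its mean displacement over $E_2$ minus its mean displacement over $E_3$. This does not depend on the lift, and $\chi$ is a homomorphism because $\mu|_{E_2}$ and $\mu|_{E_3}$ are invariant.

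If $f^m\in G_0$ with $m\ge1$, Birkhoff's theorem shows that $\chi(f^m)/m$ is the difference between the means of $\rho$ over $E_2$ and over $E_3$. These means lie in disjoint intervals, so $\chi(f^m)\ne0$. \qed

\section{Proofs of Theorems A and B}

\begin{proof}[Proof of Theorem A]
Suppose that (1) fails, and let $f$ be as in (2). Replacing $f$ by $f^2$, we may assume that it preserves orientation. If a positive power of $f$ has a ladder, apply Proposition \ref{withladder} to that power. Otherwise apply Proposition \ref{without}.
\end{proof}

\begin{proof}[Proof of Theorem B]
Let $G$ have no non-abelian free subgroup, and let $f\in G$ be non-trivial. If $f$ reverses orientation, it survives in $\Z/2\Z$. On the orientation-preserving subgroup $G^+$, the rotation number on the boundary circle is a homomorphism, by Margulis's theorem. If it is non-zero on $f$, then $f$ survives in $G/[G^+,G^+]$.

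Otherwise $f$ fixes a boundary point. It also fixes an interior point, by Brouwer's theorem, since it has recurrent points. Let $G$ act on the double of the disk. There $f$ has three fixed points. It has infinite order, because a periodic orientation-preserving homeomorphism of $\Sp$ is conjugate to a rotation. Theorem A gives $G_0$ and $\chi$, and we may take $G_0$ normal. Then $f$ survives in the virtually abelian group $G/[G_0,G_0]$.

The group $F$ is finitely generated and has no non-abelian free subgroup. It is not virtually abelian, and all its proper quotients are abelian (see \cite{CFP}). So it is not residually virtually abelian, and its image under any action is a proper quotient.
\end{proof}

\section{Examples}

We prove Theorem C by realizing a spinal group of tree automorphisms. Groups of this kind with growing degrees were studied by E.~Fink \cite{F}, and A.~Navas \cite{N} realized a related group in class $C^1$ on the interval. Here the growth of the degrees is what gives smoothness.

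\subsection{The construction}

Let $\mathbb D$ be the closed unit disk. Fix a smooth function $\theta$ equal to $1$ on $[0,1/2]$ and to $0$ on $[3/4,1]$. For $q\ge3$, the map
$$\tau_q(z)=e^{2\pi i\theta(|z|)/q}z$$
preserves area, and $\tau_q\to\mathrm{Id}$ in the $C^\infty$ topology as $q\to\infty$. Choose a similarity $\varphi_{q,0}$ from $\mathbb D$ into $\{|z|<1/2\}$ such that the maps $\varphi_{q,j}=e^{2\pi ij/q}\varphi_{q,0}$, for $j\in\Z/q\Z$, have disjoint images.

Given a sequence $(q_n)_{n\ge1}$, consider the tree of words $v=j_1\cdots j_n$ with $j_k\in\Z/q_k\Z$. Put
$$\varphi_v=\varphi_{q_1,j_1}\circ\cdots\circ\varphi_{q_n,j_n},\qquad D_v=\varphi_v(\mathbb D),\qquad a_v=\varphi_v\tau_{q_{n+1}}\varphi_v^{-1},$$
where $a_v$ is extended by the identity. Define
$$a=\tau_{q_1},\qquad b=\prod_{n\ge0}a_{0^n1},\qquad G=\langle a,b\rangle.$$
The factors of $b$ have disjoint supports. The map $\varphi_{0^n1}$ depends only on $q_1,\dots,q_{n+1}$. So we can choose $q_{n+2}$ inductively, large enough that $\|a_{0^n1}-\mathrm{Id}\|_{C^n}\le2^{-n}$. Then $b$ is a $C^\infty$ homeomorphism with Jacobian $1$, hence a diffeomorphism.

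\subsection{Proof of Theorem C}

The group $G$ permutes the disks $D_v$, so it acts on the tree. Let $Y_v$ be $D_v$ minus the disks of the next level. For $g\in G$, the restriction of $\varphi_{g(v)}^{-1}g\varphi_v$ to $\varphi_v^{-1}(Y_v)$ is a power of $\tau_{q_{n+1}}$, where $n$ is the length of $v$. This holds for the generators and is preserved under composition. The union of the $Y_v$ is dense, so the kernel of the action on the tree is abelian.

For the image we use the following theorem of \cite{JNS}: a group of homeomorphisms of bounded type of the path space of a Bratteli diagram is amenable if its isotropy groups of germs are amenable. For our tree, \emph{bounded type} means two things. An element acts by a mere change of prefix below all but boundedly many vertices of each level, and it acts in this way near all but finitely many boundary points.

For $a$ there is no exceptional vertex below the root. For $b$ there are two on each level, and the only exceptional boundary point is $0^\infty$. The isotropy group of germs at $0^\infty$ is generated by the germ of $b$. Every other one is conjugate to it or trivial. So the image, and hence $G$, is amenable.

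It remains to show that $G$ is not virtually solvable. Let $G_n=\langle a_n,b_n\rangle$ be the group built from the sequence $(q_{n+1},q_{n+2},\dots)$. The element $b$ is supported in $D_0\cup D_1$, where it acts as copies of $b_1$ and $a_1$. The element $aba^{-1}$ is supported in $D_1\cup D_2$, where it acts in the same way. So the group they generate restricts to $G_1$ on $D_1$, and its commutator subgroup is a copy of $[G_1,G_1]$ supported in $D_1$.

By induction, $G$ is transitive on each level and contains a copy of $[G_n,G_n]$ supported in $D_{1^n}$. This copy acts non-trivially on the tree, since $b_n$ and $a_nb_na_n^{-1}$ act differently. Hence, for every $v$, the subgroup $H_v$ of elements supported in $D_v$ acts non-trivially on the tree. So does $[H_v,H_v]$: take the commutator of an element of $H_v$ moving some vertex $v'$ with an element of $H_{v'}$ that acts non-trivially.

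Let $H$ be a normal subgroup of $G$ containing an element $g$ that moves a vertex $v$. For $r,r'\in H_v$, the commutator of $g$ and $r$ belongs to $H$ and agrees with $r^{\pm1}$ on $D_v$. Taking a further commutator with $r'$ shows that $[H_v,H_v]\subset H$. Commutators of $g$ with elements of $[H_v,H_v]$ then show that $[H,H]$ also acts non-trivially on the tree. By induction, $H$ is not solvable. A normal subgroup of finite index acts non-trivially on the tree, because the orbits of $G$ on the levels are unbounded in size. Therefore $G$ is not virtually solvable. \qed

\end{document}
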